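\documentclass[letterpaper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\ess}{\mathbf S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\LK}{L_{K(n)}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator*{\holim}{holim}
\newcommand{\can}{\mathrm{can}}

\theoremstyle{plain}
\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{ex}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}

\begin{document}
\title{The Segal conjecture for $K(n)$-local smash powers}
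\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Segal conjecture for smash powers recovers a bounded below spectrum, up to $p$-completion, from the Tate construction on its $p$-th smash power. We find what takes its place in the $K(n)$-local category. For every spectrum $X$ and every $1\le r\le n$, the Tate diagonal identifies $L_{n-r}\LK X$ with the homotopy limit of the proper Tate constructions on the smash powers $\LK(X^{\wedge V})$, where $V$ runs through the elementary abelian $p$-groups of rank at least $r$. We also identify every chromatic layer of these Tate constructions, for all finite groups.

The proof rests on the fact that the Frobenius of Lubin--Tate theory is \'etale, and classifies the constant quotients of the universal $p$-divisible group. The case of the sphere spectrum, the group of order $p$ and the top chromatic layer is a recent theorem of P.~Huang.
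\end{abstract}

\section{Introduction}

For a spectrum $X$ and a prime $p$ there is a natural map $X\to (X^{\wedge p})^{tC_p}$, the Tate diagonal. When $X$ is bounded below this map is a $p$-completion. For the sphere spectrum that statement is the Segal conjecture for $C_p$, proved by Lin \cite{Lin} and Gunawardena \cite{Gun}. The general case is due to Lun{\o}e-Nielsen and Rognes \cite{LNR} under a finite type hypothesis, and to Nikolaus and Scholze \cite{NS} without it. For larger groups see \cite{BR} and \cite{NikSegal}.

For periodic spectra the statement fails badly. By work of Greenlees, Hovey and Sadofsky \cite{GS,HSa}, the Tate construction on a $K(n)$-local spectrum is $L_{n-1}$-local. For an abelian $p$-group of rank $r$ the height drops by $r$ \cite{six}. These results say where the Tate spectrum lives, and leave open the problem of saying what it is.

An answer for finite complexes of type $n-1$ was proposed by Hopkins and Mahowald, and is recorded in \cite{AMS}. It resembles the chromatic splitting conjecture for the spectrum $L_{n-1}\LK\ess$. Huang \cite{Huang} has recently explained the resemblance by proving that
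$$L_{n-1}\LK Y\simeq \big((\LK Y)^{tC_p}\big)^{h\F_p^\times}$$
when $Y$ is a finite complex of type $n-1$. This is the closest earlier result that we know of. It concerns one chromatic layer, one group and finite spectra.

In this paper we remove all three restrictions. For a finite group $A$ and an arbitrary spectrum $X$, put
$$T_A(X)=\big(\LK(X^{\wedge A})\big)^{\tau A}.$$
Here $(-)^{\tau A}$ is the proper Tate construction, which is the usual one when $A=C_p$. The spectrum $T_A(X)$ is trivial unless $A$ is an abelian $p$-group of rank at most $n$. The Tate diagonal gives a map $\LK X\to T_A(X)$, and our main result (\ref{thm:limit}) is that for $1\le r\le n$ these maps assemble to an equivalence
$$L_{n-r}\LK X\;\simeq\;\holim_{\operatorname{rank}V\ge r}T_V(X).$$
The homotopy limit is taken over elementary abelian $p$-groups and injective homomorphisms. No finiteness or connectivity is required of $X$.

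The individual terms are understood as well. Let $m<n$, let $k=n-m$ and let $U=(\Z/p^N)^k$. For every subgroup $A$ of $U$ there is (\ref{thm:layers}) an equivalence
$$L_{K(m)}T_A(X)\simeq\big(L_{K(m)}T_U(X)\big)^{hP_A},$$
where $P_A\subseteq GL_k(\Z/p^N)$ is the pointwise stabilizer of $A$. Groups of rank greater than $k$ contribute nothing at height $m$. In particular
$$L_{K(m)}\LK X\simeq\big(L_{K(m)}T_U(X)\big)^{hGL_k(\Z/p^N)},$$
and Huang's theorem is the case $k=N=1$, $X=\ess$. It also follows (\ref{cor:split}) that $L_{K(m)}\LK X$ is a retract of $L_{K(m)}T_{C_p}(X)$ for every $m<n$. Below the top layer the Tate diagonal for $C_p$ need not be an equivalence, even after taking $\F_p^\times$-fixed points (\ref{ex:sharp}), so the groups of higher rank cannot be dispensed with.

All of this comes from one geometric fact (\ref{thm:etale}). Let $E$ be Lubin--Tate theory of height $n$, and let $\bG$ be its $p$-divisible group. The Frobenius $E\to E^{\tau A}$ is an \'etale map, and it classifies surjections from the Tate module of $\bG$ to the dual of $A$. The spectrum $T_A(X)$ is obtained by extending scalars along this \'etale map in the $K(n)$-local $E$-based Adams resolution of $X$ (\ref{thm:formula}). Over the locus of height $m$, the \'etale map belonging to $U$ is the Igusa covering.

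These are identifications of spectra. We do not calculate their homotopy groups, and we do not decide any case of the chromatic splitting conjecture.

The paper is organized as follows. Section 2 explains the plan and collects the facts about Lubin--Tate theory that we use throughout. Section 3 sets up smash powers and the Tate diagonal. In Section 4 we prove that the Frobenius is \'etale, and in Section 5 we use this to analyze smash powers of modules. Section 6 contains the descent to spectra and some examples.

\section{Guide to the argument}

Notation: we fix a prime $p$ and a height $n\ge1$, and work in the $\infty$-category of $p$-local spectra. Commutative ring spectra are $E_\infty$-rings, $L_m$ is $E(m)$-localization, and $K(0)=H\mathbb Q$. We write $\cA$ for the category of finite abelian $p$-groups and injective homomorphisms. The rank of $A\in\cA$ is the dimension of $A/pA$, and $A^*$ is the group of characters $A\to S^1$.

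\subsection{Two maps to the Tate construction}

There are two ring maps from $E$ to $E^{\tau A}$, the canonical map and the Frobenius. A point of $\Spec\pi_0E^{\tau A}$ is an isogeny $\bG_1\to\bG_2$ whose kernel is identified with $A^*$. The canonical map remembers $\bG_1$, and the Frobenius remembers $\bG_2$.

The canonical map is the one used in character theory \cite{HKR,Sta}. It is inseparable in characteristic $p$, since a point of $\bG_1$ can be moved infinitesimally. From the point of view of $\bG_2$, however, the isogeny is a covering space, and covering spaces deform uniquely. So the Frobenius is \'etale, and questions about it become questions about finite sets with group actions. For $A=C_p$ at height $n-1$ this is visible in a calculation of Hahn \cite{Hahn}, on which Huang's proof is based.

\subsection{Lubin--Tate theory}\label{sec:LT}

Let $\Gamma$ be the Honda formal group of height $n$ over $\kappa=\F_{p^n}$. It is defined over $\F_p$, and multiplication by $p$ is the $n$-th power of its Frobenius endomorphism. Let $E$ be the associated commutative ring spectrum \cite{GH}, and write
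$$\cO=\pi_0E=W(\kappa)[[u_1,\dots,u_{n-1}]],\qquad I_m=(u_0,\dots,u_{m-1}),\qquad \fm=I_n,$$
with $u_0=p$ and $u_n=1$. Let $x$ be a coordinate on the universal deformation of $\Gamma$. The finite free group schemes
$$\bG[p^j]=\Spec \cO[[x]]/([p^j](x))=\Spec E^0(BC_{p^j})$$
form a $p$-divisible group $\bG$ over $\Spec\cO$. A geometric point $\cO\to\Omega$ has \emph{height $m$} if it kills $I_m$ but not $u_m$. At such a point $\bG[p^j](\Omega)\cong(\Z/p^j)^{n-m}$.

On $E$-modules the chromatic localizations are algebraic \cite{GM,Hov}. For $m<n$, the module $L_mQ$ is the cofiber of the map $\Gamma_{I_{m+1}}Q\to Q$ from the $I_{m+1}$-power torsion part of $Q$, and $L_{K(m)}Q=Q[u_m^{-1}]^\wedge_{I_m}$. Thus $Q$ is $K(m)$-acyclic if and only if $(Q/I_m)[u_m^{-1}]=0$, where $Q/I_m$ is the iterated cofiber. The functor $\LK$ is completion at $\fm$.

We say that $Q$ has \emph{pure height $m$} if $\pi_*Q$ is $I_m$-power torsion and $u_m$ acts invertibly on it. The fiber of $L_mQ\to L_{m-1}Q$ is $(\Gamma_{I_m}Q)[u_m^{-1}]$, which has pure height $m$. Here $L_{-1}=0$.

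A module over a complete Noetherian local ring is \emph{pro-free} if it is the completion of a free module. Pro-free modules are flat, and they stay pro-free under extension of scalars along a finite local homomorphism. A map between pro-free modules is an isomorphism as soon as it is one modulo the maximal ideal. Compare \cite[Appendix A]{HSt}.

\subsection{Descent}

Consider the cosimplicial commutative ring spectrum
$$C^q=\LK(E^{\wedge(q+1)}).$$
If $G_n$ is the extended Morava stabilizer group, then $\pi_*C^q$ is the $\pi_*E$-algebra $\Cont(G_n^q,\pi_*E)$ of continuous functions \cite{DH}. We pass from $E$ to the sphere in the same way as Huang does.

\begin{lemma}\label{lem:descent}
If $F$ is an exact functor from $K(n)$-local spectra to spectra, then $F(\LK\ess)\to\Tot F(C^\bullet)$ is an equivalence.
\end{lemma}
\begin{proof}
By \cite[Propositions 10.10 and 3.20]{Mat}, which rest on the smash product theorem of Hopkins and Ravenel, the tower of partial totalizations of $C^\bullet$ is pro-constant with value $\LK\ess$. Partial totalizations are finite limits, so $F$ commutes with them. Every functor preserves pro-constant towers.
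\end{proof}

\section{The Tate diagonal}

In this section we recall the Tate diagonal, in the relative form needed for descent.

\subsection{The proper Tate construction}\label{sec:tate}

Let $A$ be a finite group and let $Z$ be a spectrum with an action of $A$. The \emph{proper Tate construction} $Z^{\tau A}$ is the geometric $A$-fixed point spectrum of the Borel complete $A$-spectrum $F(EA_+,Z)$. This is an exact, lax symmetric monoidal functor of $Z$. It receives a natural map from $Z^{hA}$, and it vanishes on spectra induced from proper subgroups. If the action is trivial we write $\can\colon Z\to Z^{hA}\to Z^{\tau A}$ for the canonical map.

Suppose that $A\in\cA$. Let $e\in E^0(BA)$ be the product of the Euler classes of the nontrivial characters, that is, the Euler class of the reduced regular representation. The $\cO$-module $E^0(BA)$ is finite free, $E^1(BA)=0$, and $\Spec E^0(BA)$ is the scheme of homomorphisms $A^*\to\bG$ \cite[\S5]{HKR}. Hence for a $K(n)$-local $E$-module $M$ with trivial action,
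\begin{equation}\label{eq:trivial}
\pi_*M^{hA}=\pi_*M\otimes_\cO E^0(BA),\qquad \pi_*M^{\tau A}=\pi_*M\otimes_\cO E^0(BA)[e^{-1}].
\end{equation}

\subsection{Smash powers}\label{sec:smash}

\begin{Def}
Let $C$ be a $K(n)$-local commutative ring spectrum and let $M$ be a $K(n)$-local $C$-module. We write $N_A^C(M)$ for the $K(n)$-localization of the smash product over $C$ of copies of $M$ indexed by $A$. The group $A$ acts by permuting the factors, and we put
$$T_A^C(M)=N_A^C(M)^{\tau A}.$$
For $C=\LK\ess$ and $M=\LK X$ this is the spectrum $T_A(X)$ of the introduction.
\end{Def}

The next lemma and its proof follow \cite[Proposition III.1.1]{NS}.

\begin{lemma}\label{lem:exact}
The functor $T_A^C$ is exact.
\end{lemma}
\begin{proof}
A cofiber sequence $M'\to M\to M''$ gives a finite equivariant filtration of $N_A^C(M)$. Its $j$-th layer is a sum indexed by the subsets of $A$ with $j$ elements, the subset recording which factors are $M''$ and which are $M'$. The extreme layers are $N_A^C(M')$ and $N_A^C(M'')$. A nonempty proper subset of $A$ has a proper stabilizer, so the remaining layers are finite sums of spectra induced from proper subgroups. They are killed by $(-)^{\tau A}$.
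\end{proof}

The same argument shows that $X\mapsto(X^{\wedge A})^{\tau A}$ is exact. The identity is initial among the exact lax symmetric monoidal endofunctors of spectra \cite{NikYoneda}, \cite[\S III.3]{NS}. So there is a unique lax symmetric monoidal transformation $X\to(X^{\wedge A})^{\tau A}$, the \emph{Tate diagonal}; see also \cite{Yuan}. By uniqueness it is equivariant for the action of $\Aut(A)$ on the target. We define $\delta$ to be the composite
$$\delta\colon M\to(M^{\wedge A})^{\tau A}\to T_A^C(M).$$
For $M=C$ this is a map of commutative ring spectra $\varphi\colon C\to C^{\tau A}$, the \emph{Frobenius}. In general $(\varphi,\delta)$ is a map of pairs consisting of a ring and a module, and it is natural in the pair $(C,M)$.

From now on \emph{$C^{\tau A}$ is regarded as a $C$-algebra through $\varphi$} unless we say otherwise. Then $\delta$ extends to a natural map
$$\beta\colon C^{\tau A}\wedge_CM\to T_A^C(M).$$

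If $y\in\pi_0M$, then $\delta(y)$ is the image of the smash power $y^{\wedge A}\in\pi_0N_A^C(M)^{hA}$. This follows from naturality with respect to $y\colon\ess\to M$, since the Tate diagonal of $\ess$ is the unit. In particular, on $\pi_0$ the Frobenius is the power operation $\pi_0C\to C^0(BA)$ followed by the map to $\pi_0C^{\tau A}$.

\section{The Frobenius of Lubin--Tate theory}

In this section we identify the $\cO$-algebra $\pi_0E^{\tau A}$. Throughout, $A\in\cA$ is a group of order $p^d$.

\subsection{Constant quotients}

\begin{Def}
Let $\mathbb H$ be a $p$-divisible group over a commutative ring $B$, and choose $j$ with $p^jA=0$. We let $Y_A(\mathbb H)$ be the functor taking a $B$-algebra $B'$ to the set of surjective homomorphisms from $\mathbb H[p^j]_{B'}$ to the constant group scheme $A^*$. We write $Y_A=Y_A(\bG)$.
\end{Def}

This does not depend on $j$, because the kernel of $p\colon\mathbb H[p^{j+1}]\to\mathbb H[p^j]$ is the image of multiplication by $p^j$. An injection $A\to A'$ induces a map $Y_{A'}(\mathbb H)\to Y_A(\mathbb H)$. Since $A^*$ is \'etale, a surjective homomorphism $\mathbb H[p^j]\to A^*$ is automatically faithfully flat.

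\begin{lemma}\label{lem:fibers}
The functor $Y_A$ is formally \'etale over $\cO$. Its value at a geometric point of height $m$ is the set of surjections $(\Z/p^j)^{n-m}\to A^*$.
\end{lemma}
\begin{proof}
A morphism to the \'etale scheme $A^*$ extends uniquely over a nilpotent thickening of its source. By uniqueness, the extension of a homomorphism is a homomorphism, and surjectivity depends only on the underlying spaces. Over an algebraically closed field a homomorphism to $A^*$ factors through the group of components.
\end{proof}

\subsection{Power operations and isogenies}\label{sec:AHS}

Recall that a deformation of $\Gamma$ over a complete Noetherian local ring $B$ consists of a formal group $G$ over $B$, a map $i$ from $\kappa$ to the residue field, and an isomorphism from the special fiber of $G$ to $i^*\Gamma$. Deformations are classified by local homomorphisms $\cO\to B$. A finite subgroup $H\subseteq G$ of order $p^d$ reduces to the kernel of the $d$-th power of the relative Frobenius. This makes $G/H$ a deformation, with $i$ replaced by $i\sigma^d$, where $\sigma(a)=a^p$. See \cite{Str}.

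A homomorphism $A^*\to\bG$ is a closed embedding exactly when $e$ is invertible. So by (\ref{eq:trivial}), the ring $\pi_0E^{\tau A}$ with its \emph{canonical} $\cO$-algebra structure classifies closed embeddings $\iota\colon A^*\to\bG$. If $A$ has rank greater than $n$ this ring is zero and $Y_A$ is empty. We therefore assume for the rest of the section that the rank is at most $n$.

Let $D$ be the image of $E^0(BA)$ in $\pi_0E^{\tau A}$. It is a complete local ring with residue field $\kappa$, it has no $e$-torsion, and $\pi_0E^{\tau A}=D[e^{-1}]$. The canonical map and the Frobenius restrict to ring homomorphisms
$$s,t\colon\cO\to D,$$
and $s$ is finite. The ring $D$ is a quotient of the ring classifying level structures on $A^*$, since a closed embedding is a level structure. We use the following theorem of Ando, Hopkins and Strickland, specialized to $D$.

\begin{theo}[{\cite{Ando}, \cite[\S3 and \S12]{AHS}}]\label{thm:AHS}
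The map $t$ is a local homomorphism. The power operation on $E^0(\mathbb{CP}^\infty)$ defines an isogeny $\psi\colon s^*\bG\to t^*\bG$ over $D$, whose kernel is the divisor $H=\sum_{\chi\in A^*}[\iota(\chi)]$. This isogeny identifies the deformation classified by $t$ with the quotient deformation $s^*\bG/H$.
\end{theo}

Let $j\ge d$, so that $p^j$ kills $H$. There is a unique isogeny $\psi^\vee\colon t^*\bG\to s^*\bG$ with $\psi^\vee\psi=p^j$, and it gives an exact sequence
\begin{equation}\label{eq:dual}
0\to s^*\bG[p^j]/H\to t^*\bG[p^j]\xrightarrow{\psi^\vee}H\to0.
\end{equation}
Over $D[e^{-1}]$ the map $\iota$ is an isomorphism onto $H$, so we obtain a surjection
$$\rho=\iota^{-1}\psi^\vee\colon t^*\bG[p^j]\to A^*.$$

\subsection{The Frobenius is \'etale}

The proof below uses the analogue for formal groups of the Atkin--Lehner involution. The finiteness of $t$ goes back to Strickland \cite{Str}.

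\begin{theo}\label{thm:etale}
The map $t\colon\cO\to D$ is finite, and $\rho$ defines an isomorphism $\Spec\pi_0E^{\tau A}\cong Y_A$ over $\Spec\cO$. The Frobenius $\varphi\colon E\to E^{\tau A}$ is an \'etale map of commutative ring spectra.
\end{theo}
\begin{proof}
Let $S$ be the $\cO$-scheme of finite locally free closed subgroups of $\bG[p^j]$ of order $p^d$. Let $S'$ be the corresponding scheme for the order $p^{nj-d}$. Both are closed subschemes of Grassmannians. Over a field containing $\kappa$, the only closed subgroup of $\Gamma$ of order $p^i$ is the one defined by $x^{p^i}=0$. So the closed fibers of $S$ and $S'$ consist of one point each, with residue field $\kappa$. It follows that $S$ and $S'$ are finite over $\cO$, and that they are the spectra of complete local rings $\cO_S$ and $\cO_{S'}$.

Local homomorphisms out of $\cO_S$ classify pairs $(G,H)$, where $G$ is a deformation and $H\subseteq G[p^j]$ has order $p^d$. Similarly for $\cO_{S'}$. The rule
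$$(G,H)\mapsto(G/H,\;G[p^j]/H)$$
takes pairs of either kind to pairs of the other kind. Applying it twice gives $(G/G[p^j],\,p^{-j}H/G[p^j])$. Multiplication by $p^j$ identifies this pair with $(G,H)$. The identification is one of deformations, because $p^j$ is the $nj$-th power of the Frobenius on $\Gamma$ and $\sigma^{n}$ is the identity of $\kappa$. Thus the rule gives an isomorphism $\cO_{S'}\cong\cO_S$. The universal subgroups $H$ and $H'$ are related by an isomorphism $\bG[p^j]_{S'}/H'\cong H$, as in (\ref{eq:dual}).

The kernel of $\psi$ is classified by a finite map $\cO_S\to D$. By Theorem \ref{thm:AHS}, the map $t$ is the composite
$$\cO\to\cO_{S'}\cong\cO_S\to D,$$
and so it is finite.

Let $W\to S$ be the scheme of isomorphisms $A^*\cong H$. Regard $W$ as an $\cO$-scheme through $S$. Then it classifies closed embeddings $A^*\to\bG[p^j]$, so $W=\Spec D[e^{-1}]$. Now regard $W$ as an $\cO$-scheme through $S'$, that is, through $t$. Then it classifies subgroups $H'$ together with an isomorphism $\bG[p^j]/H'\cong A^*$. These are the same as surjections $\bG[p^j]\to A^*$, so $W=Y_A$, and the universal surjection is $\rho$.

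Consequently $t\colon\cO\to D[e^{-1}]$ is of finite type, and it is formally \'etale by Lemma \ref{lem:fibers}. Since $\cO$ is Noetherian it is \'etale. Both $E$ and $E^{\tau A}$ are even, and $\varphi$ takes a unit of degree $2$ to a unit, so $\varphi$ is \'etale.
\end{proof}

If $U=(\Z/p^N)^{n-m}$, then over $(\cO/I_m)[u_m^{-1}]$ the scheme $Y_U$ parametrizes trivializations of the \'etale quotient of $\bG[p^N]$. This is the Igusa covering mentioned in the introduction.

\section{Smash powers over perfect rings}

We now extend Theorem \ref{thm:etale} to the rings $C^q$ and to modules over them. The cosimplicial structure maps of $C^\bullet$ do not all respect one chosen $E$-algebra structure, so we take care to state the result without reference to such a structure.

\subsection{The comparison map}

\begin{Def}
A $K(n)$-local commutative ring spectrum $C$ is \emph{perfect} if $\pi_*C$ is even and there is a map of commutative ring spectra $E\to C$ for which $\pi_0C$ is a pro-free $\cO$-module and the $p$-th power map of $\pi_0C/\fm$ is bijective. A $C$-module is \emph{finitely resolved} if it lies in the thick subcategory generated by the modules $\LK(C\wedge J_+)$, where $J$ runs through all sets.
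\end{Def}

The rings $C^q$ are perfect, since $\pi_0C^q/\fm$ is a ring of locally constant functions with values in $\kappa$.

\begin{lemma}\label{lem:resolved}
If $C$ is perfect and $X$ is any spectrum, then $\LK(C\wedge X)$ is finitely resolved.
\end{lemma}
\begin{proof}
The graded ring $\pi_*E$ has finite global dimension. Hence the $E$-module $E\wedge X$ lies in the thick subcategory generated by the modules $E\wedge J_+$. Apply the exact functor $\LK(C\wedge_E-)$.
\end{proof}

\begin{prop}\label{prop:beta}
Let $C$ be perfect, with $E\to C$ as in the definition, and let $A\in\cA$. The map $E^{\tau A}\wedge_EC\to C^{\tau A}$ given by naturality of the Frobenius is an equivalence. For every finitely resolved $C$-module $M$ the map
$$\beta\colon C^{\tau A}\wedge_CM\to T_A^C(M)$$
is an equivalence.
\end{prop}
\begin{proof}
If $A$ has rank greater than $n$, all the terms are modules over $E^{\tau A}=0$. Otherwise we show that the map $E^{\tau A}\wedge_EM\to T_A^C(M)$ induced by $\delta$ is an equivalence. The case $M=C$ is the first assertion, and the second then follows. By Lemma \ref{lem:exact} we may assume that $M=\LK(C\wedge J_+)$. This module is even, and $M_0=\pi_0M$ is pro-free over $\cO$.

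We have $N_A^C(M)=\LK(C\wedge(J^A)_+)$. Decompose the $A$-set $J^A$ according to stabilizers. There are finitely many pieces. The fixed points are the diagonal copy of $J$, and each of the other pieces is induced from a proper subgroup. Hence the projection $N_A^C(M)\to M$ to the diagonal summand, on which $A$ acts trivially, induces an equivalence $T_A^C(M)\simeq M^{\tau A}$. By (\ref{eq:trivial}) and flatness, it remains to show that
$$M_0\otimes_{\cO,t}D[e^{-1}]\to M_0\otimes_{\cO,s}D[e^{-1}]$$
is an isomorphism.

Since $M_0$ is flat, $M_0\otimes_{\cO,s}D$ is a submodule of the target. It contains $\delta(y)$ for every $y\in M_0$, because $\delta(y)$ comes from the homotopy fixed points. Our map is therefore obtained by inverting $e$ in a $D$-linear map
$$M_0\otimes_{\cO,t}D\to M_0\otimes_{\cO,s}D.$$
Both $s$ and $t$ are finite and local, so these $D$-modules are pro-free. It suffices to check that the map is bijective modulo the maximal ideal of $D$.

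The augmentation ideal of $E^0(BA)$ maps into this maximal ideal. So the reduction of $\delta(y)$ is found by forgetting the group action on $y^{\wedge A}$ and taking its diagonal component modulo $\fm$. Writing $M_0/\fm=\bigoplus_J\pi_0C/\fm$, the reduced map is the linearization of the $\sigma^d$-semilinear map
$$(c_i)_{i\in J}\mapsto(c_i^{p^d})_{i\in J},$$
where $p^d$ is the order of $A$. This is bijective because $C$ is perfect.
\end{proof}

\subsection{Functoriality}\label{sec:functor}

For a perfect $C$, let $\bG_C$ be the $p$-divisible group over $\pi_0C$ with $\bG_C[p^j]=\Spec C^0(BC_{p^j})$. Its formation commutes with base change along maps of perfect ring spectra. We write $Y_A(C)=Y_A(\bG_C)$.

\begin{prop}\label{prop:natural}
For a perfect $C$ the Frobenius $C\to C^{\tau A}$ is \'etale, and there is an isomorphism $\Spec\pi_0C^{\tau A}\cong Y_A(C)$ over $\Spec\pi_0C$. It is natural for all maps of commutative ring spectra between perfect ring spectra, and for automorphisms of $A$.
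\end{prop}
\begin{proof}
Over $\pi_0C^{\tau A}$, the characters of $A$ define a homomorphism $\iota_C\colon A^*\to\can^*\bG_C$. The Frobenius of the ring spectrum $F((BC_{p^j})_+,C)$ is, by (\ref{eq:trivial}), a $\varphi$-semilinear ring map
$$C^0(BC_{p^j})\to C^0(BC_{p^j})\otimes_{\pi_0C,\can}\pi_0C^{\tau A}.$$
For varying $j$ these define a morphism $\psi_C\colon\can^*\bG_C\to\varphi^*\bG_C$. Both $\iota_C$ and $\psi_C$ are natural in $C$ and for automorphisms of $A$. For $C=E$ they are the maps $\iota$ and $\psi$ of Section \ref{sec:AHS}, by naturality of power operations for the maps $BC_{p^j}\to\mathbb{CP}^\infty$.

Choose $E\to C$ as in the definition of a perfect ring spectrum. Then $\iota_C$ and $\psi_C$ are base changes of $\iota$ and $\psi$. So $\psi_C$ is an isogeny and $\iota_C$ is an isomorphism onto its kernel. Hence $\rho_C=\iota_C^{-1}\psi_C^\vee$ is defined. It is determined by $\iota_C$ and $\psi_C$, so it gives a natural map $\Spec\pi_0C^{\tau A}\to Y_A(C)$, independent of the choice. By Proposition \ref{prop:beta} this map is a base change of the isomorphism in Theorem \ref{thm:etale}, and $C\to C^{\tau A}$ is a base change of an \'etale map.
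\end{proof}

We recall Lurie's rigidity theorem \cite[Theorem 7.5.0.6 and Corollary 7.5.4.6]{HA}. Every \'etale $\pi_0C$-algebra is realized by an \'etale $C$-algebra $B$. Moreover, for any commutative $C$-algebra $B'$, the space of $C$-algebra maps $B\to B'$ is equivalent to the set of $\pi_0C$-algebra maps $\pi_0B\to\pi_0B'$. It follows that the $\infty$-category of \'etale maps $C\to B$ is equivalent to the $\infty$-category of commutative ring spectra $C$ equipped with an \'etale $\pi_0C$-algebra.

The affine \'etale scheme $Y_A(C)$ is a contravariant functor of $C$ and of $A\in\cA$. So Proposition \ref{prop:natural} and rigidity make
$$(A,C)\mapsto(C\to C^{\tau A})$$
a functor on the product of $\cA$ with the $\infty$-category of perfect ring spectra. It extends the given functoriality in $C$ and the given actions of the groups $\Aut(A)$. The injection $0\to A$ induces the Frobenius.

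\subsection{Galois descent}

Let $C$ be perfect, and choose $E\to C$ as in the definition. Fix $N\ge1$ and $0\le m<n$, and put $U=(\Z/p^N)^{n-m}$. For a subgroup $A\subseteq U$, let $P_A\subseteq\Aut(U)$ consist of the automorphisms that fix $A$ pointwise.

The group $\Aut(U)$ acts transitively on the set of injections $A\to U$. Indeed, $U$ is an injective $\Z/p^N$-module. So each injection extends to an embedding of the injective hull of $A$ as a direct summand of $U$, and any two complements are free of the same rank.

\begin{lemma}\label{lem:galois}
Let $A\subseteq U$ be a subgroup.
\begin{enumerate}
\item For every $C$-module $M$ the map
$L_{K(m)}(C^{\tau A}\wedge_CM)\to\big(L_{K(m)}(C^{\tau U}\wedge_CM)\big)^{hP_A}$
is an equivalence.
\item For every $C$-module $Q$ of pure height $m$ the map
$C^{\tau A}\wedge_CQ\to(C^{\tau U}\wedge_CQ)^{hP_A}$
is an equivalence.
\end{enumerate}
\end{lemma}
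\begin{proof}
The geometric points of $Y_U$ are surjections onto $U^*$, so $P_A$ acts freely on them. Hence $Y_U\to Y_U/P_A$ is a finite \'etale $P_A$-torsor, and $Y_U/P_A$ is affine and \'etale over $\cO$. The same holds after base change to $\pi_0C$.

Let $B$ be the \'etale $C$-algebra that realizes $Y_U(C)/P_A$. Then $C^{\tau U}$ is a $B$-algebra with an action of $P_A$, and it is a finitely generated projective $B$-module. For every $B$-module $Z$ the map
\begin{equation}\label{eq:galois}
Z\to(C^{\tau U}\wedge_BZ)^{hP_A}
\end{equation}
is an equivalence. Indeed, by Galois descent for ordinary rings, the homotopy fixed point spectral sequence is concentrated in cohomological degree zero, where it is $\pi_*Z$.

The map $Y_U\to Y_A$ factors through $Y_U/P_A$. Consider a geometric point of $\Spec\cO$ of height $m$. By Lemma \ref{lem:fibers}, the fiber of $Y_U$ over it is an $\Aut(U)$-torsor. The fiber of $Y_A$ is the quotient of this torsor by $P_A$, by the transitivity noted above. An \'etale map that is bijective on geometric points is an isomorphism. So $Y_U/P_A\to Y_A$ is an isomorphism over $(\cO/I_m)[u_m^{-1}]$. Since $\pi_0C^{\tau A}$ and $\pi_0B$ are flat over $\cO$, the cofiber $F$ of $C^{\tau A}\to B$ satisfies
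$$(F/I_m)[u_m^{-1}]=0.$$

It follows that $F\wedge_CM$ is $K(m)$-acyclic. So the source of the map in (1) is $Z=L_{K(m)}(B\wedge_CM)$. As $C^{\tau U}$ is a retract of a finite free $B$-module, we have $L_{K(m)}(C^{\tau U}\wedge_CM)\simeq C^{\tau U}\wedge_BZ$. Now (1) follows from (\ref{eq:galois}).

The module $F\wedge_CQ$ has pure height $m$, and its reduction modulo $I_m$ is $(F/I_m)[u_m^{-1}]\wedge_CQ=0$. An $I_m$-power torsion module with trivial reduction is trivial. So $C^{\tau A}\wedge_CQ\simeq B\wedge_CQ$, and (2) also follows from (\ref{eq:galois}).
\end{proof}

\subsection{The homotopy limit}

Let $\cA_{N,r}$ be the full subcategory of $\cA$ on the groups that are killed by $p^N$ and have rank at least $r$.

\begin{lemma}\label{lem:local}
If $C$ is perfect and $A\in\cA$ has rank at least $r$, where $1\le r\le n+1$, then every $C^{\tau A}$-module is $L_{n-r}$-local.
\end{lemma}
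\begin{proof}
By Lemma \ref{lem:fibers}, the scheme $Y_A$ has no points of height greater than $n-r$. So $\varphi(I_{n-r+1})$ generates the unit ideal of $\pi_0C^{\tau A}$, and $\Gamma_{I_{n-r+1}}$ vanishes on $C^{\tau A}$-modules.
\end{proof}

\begin{prop}\label{prop:limit}
Let $C$ be perfect, let $N\ge1$ and let $1\le r\le n$. For every $C$-module $M$ the map
$$M\to\holim_{A\in\cA_{N,r}}C^{\tau A}\wedge_CM$$
is an $L_{n-r}$-localization.
\end{prop}
\begin{proof}
By Lemma \ref{lem:local} the target is $L_{n-r}$-local. It does not change when $M$ is replaced by $L_{n-r}M$, since $L_{n-r}$ is smashing. We must therefore show that the map is an equivalence for $L_{n-r}M$. This module has a finite filtration whose layers are $C$-modules of pure height $m\le n-r$. Both sides are exact functors, so it suffices to treat one such layer $Q$.

Put $F(A)=C^{\tau A}\wedge_CQ$. The group $U=(\Z/p^N)^{n-m}$ belongs to $\cA_{N,r}$, and the full subcategory on $U$ is $B\Aut(U)$. We claim that $F$ is the right Kan extension of its restriction to this subcategory. The value of the Kan extension at $A$ is the homotopy limit of $F(U)$ over the action groupoid of $\Aut(U)$ on the set of injections $A\to U$.

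If $A$ has rank at most $n-m$, we may regard it as a subgroup of $U$. The groupoid is then equivalent to $BP_A$, and the claim at $A$ is Lemma \ref{lem:galois}(2). If $A$ has larger rank, the groupoid is empty. In that case $F(A)$ is $I_m$-power torsion, and it is $L_{m-1}$-local by Lemma \ref{lem:local}, so it is zero. This proves the claim.

It follows that $\holim F\simeq F(U)^{h\Aut(U)}$. This is $Q$, by Lemma \ref{lem:galois}(2) applied to the trivial subgroup.
\end{proof}

\section{The Segal conjecture}

In this section we assemble the results for the rings $C^q$ into statements about spectra.

\subsection{Descent for smash powers}

Let $X$ be a spectrum, and consider the cosimplicial $C^\bullet$-module $M^\bullet=\LK(C^\bullet\wedge X)$.

\begin{theo}\label{thm:formula}
For every $A\in\cA$ there is an $\Aut(A)$-equivariant equivalence
$$T_A(X)\simeq\Tot\big((C^\bullet)^{\tau A}\wedge_{C^\bullet}M^\bullet\big),$$
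natural in $X$. Here $(C^q)^{\tau A}$ is the \'etale $C^q$-algebra that realizes $Y_A(C^q)$. Under this equivalence and $\LK X\simeq\Tot M^\bullet$, the map $\delta\colon\LK X\to T_A(X)$ is induced by the units of these algebras.
\end{theo}
\begin{proof}
Extension of scalars is symmetric monoidal. Hence
$$N_A^{C^\bullet}(M^\bullet)\simeq\LK(C^\bullet\wedge X^{\wedge A})$$
as cosimplicial spectra with an action of the symmetric group on the set $A$, where the action on $C^\bullet$ is trivial. Apply Lemma \ref{lem:descent} to the exact functor $Z\mapsto(\LK(Z\wedge X^{\wedge A}))^{\tau A}$. This gives $T_A(X)\simeq\Tot T_A^{C^\bullet}(M^\bullet)$. By Lemma \ref{lem:resolved} and Proposition \ref{prop:beta}, the natural map $\beta$ identifies the cosimplicial spectrum on the right with the one in the statement. The remaining assertions follow from Proposition \ref{prop:natural} and the naturality of $\delta$.
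\end{proof}

By Section \ref{sec:functor}, the right hand side is a functor of $A\in\cA$. We use the theorem to regard $A\mapsto T_A(X)$ as a functor on $\cA$. Its value on the trivial group is $\LK X$, and the injection $0\to A$ induces $\delta$.

\begin{remark}
Other finite groups give nothing new. If $G$ is not an abelian $p$-group of rank at most $n$, then $E^{\tau G}=0$ \cite{MNN}. The first step of the proof above applies to $G$, and it writes $T_G(X)$ as a limit of spectra that admit $E^{\tau G}$-module structures. So $T_G(X)=0$.
\end{remark}

\subsection{The main theorems}

\begin{theo}\label{thm:limit}
Let $X$ be a spectrum, let $N\ge1$ and let $1\le r\le n$. The Tate diagonals induce an equivalence
$$L_{n-r}\LK X\xrightarrow{\ \simeq\ }\holim_{A\in\cA_{N,r}}T_A(X).$$
\end{theo}
\begin{proof}
Each $T_A(X)$ in the diagram is $L_{n-r}$-local, by Theorem \ref{thm:formula} and Lemma \ref{lem:local}, so the map is defined. Lemma \ref{lem:descent}, applied to $Z\mapsto L_{n-r}\LK(Z\wedge X)$, identifies the source with $\Tot L_{n-r}M^\bullet$. Homotopy limits commute with each other, so the map is the totalization of
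$$L_{n-r}M^\bullet\to\holim_{A\in\cA_{N,r}}(C^\bullet)^{\tau A}\wedge_{C^\bullet}M^\bullet.$$
This is an equivalence in each degree by Proposition \ref{prop:limit}.
\end{proof}

The statement in the introduction is the case $N=1$.

\begin{theo}\label{thm:layers}
Let $X$ be a spectrum, let $0\le m<n$ and let $U=(\Z/p^N)^{n-m}$. For every subgroup $A\subseteq U$ the map
$$L_{K(m)}T_A(X)\to\big(L_{K(m)}T_U(X)\big)^{hP_A}$$
is an equivalence. In particular, the Tate diagonal induces an equivalence
$$L_{K(m)}\LK X\simeq\big(L_{K(m)}T_U(X)\big)^{hGL_{n-m}(\Z/p^N)}.$$
If $A\in\cA$ has rank greater than $n-m$, then $L_{K(m)}T_A(X)=0$.
\end{theo}
\begin{proof}
The functor used in the proof of Theorem \ref{thm:formula} remains exact when it is followed by $L_{K(m)}$. So Lemma \ref{lem:descent} shows that, for every $A\in\cA$, the natural map
$$L_{K(m)}T_A(X)\to\Tot L_{K(m)}\big((C^\bullet)^{\tau A}\wedge_{C^\bullet}M^\bullet\big)$$
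is an equivalence. Totalization commutes with homotopy fixed points, so the first assertion follows from Lemma \ref{lem:galois}(1). The second is the case $A=0$, and the last follows from Lemma \ref{lem:local}.
\end{proof}

\begin{cor}\label{cor:split}
For every spectrum $X$ and every $m<n$, the Tate diagonal
$$L_{K(m)}\LK X\to L_{K(m)}\big((\LK X^{\wedge p})^{tC_p}\big)$$
has a retraction, natural in $X$. For $m=n-1$ it is an equivalence onto the $\F_p^\times$-homotopy fixed points.
\end{cor}
\begin{proof}
Let $k=n-m$ and $U=(\Z/p)^k$. Let $A\subseteq U$ have order $p$, and put $G=GL_k(\F_p)$ and $Z=L_{K(m)}T_U(X)$. By Theorem \ref{thm:layers} the map in question is the restriction $Z^{hG}\to Z^{hP_A}$. Its composite with the transfer is induced by a $G$-map $Z\to Z$ whose underlying map is multiplication by the index $[G:P_A]=p^k-1$. This is an equivalence, since $Z$ is $p$-local. The last assertion is the case $k=1$ of the theorem.
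\end{proof}

\subsection{Examples}

\begin{ex}
Let $n=1$. Then $T_{C_p}(X)$ is rational, and for every spectrum $X$ we get
$$(L_{K(1)}X)[1/p]\simeq\big((L_{K(1)}X^{\wedge p})^{tC_p}\big)^{h\F_p^\times}.$$
\end{ex}

\begin{ex}
Let $Y$ be a finite complex of type $m<n$, and let $U=(\Z/p^N)^{n-m}$ act trivially on it. For an $L_m$-local spectrum $Z$ we have $Z\wedge Y\simeq L_{K(m)}Z\wedge Y$. Take $X=\ess$ in Theorem \ref{thm:layers} and smash with $Y$. Since $T_U(\ess)$ is $L_m$-local, the result is an equivalence
$$L_m\LK Y\simeq\big((\LK Y)^{\tau U}\big)^{hGL_{n-m}(\Z/p^N)}.$$
For $m=n-1$ and $N=1$ this is the theorem of \cite{Huang} quoted in the introduction.
\end{ex}

\begin{ex}
Take $X=\ess$ in Corollary \ref{cor:split}. For every $m<n$, the two unit maps
$$L_{K(m)}\ess\to L_{K(m)}\LK\ess\qquad\text{and}\qquad L_{K(m)}\ess\to L_{K(m)}\big((\LK\ess)^{tC_p}\big)$$
have the same kernel on homotopy groups, and one of them has a retraction if and only if the other does. So at every height below $n$, this weak form of chromatic splitting can be tested on the single Tate spectrum $(\LK\ess)^{tC_p}$.
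\end{ex}

\begin{ex}\label{ex:sharp}
Let $R=E^{hK}$ for a closed subgroup $K$ of $G_n$, and take $X=R$. By \cite{DH} the homotopy of the ring $M^q=\LK(C^q\wedge R)$ is $\Cont(G_n^q\times G_n/K,\pi_*E)$, so $M^q$ is perfect. The formation of $Y_A(-)$ commutes with base change, so Proposition \ref{prop:natural} gives
$$(C^q)^{\tau A}\wedge_{C^q}M^q\simeq(M^q)^{\tau A}.$$
By Theorem \ref{thm:formula} and Lemma \ref{lem:descent}, the multiplication of $R$ therefore induces an equivalence $T_A(R)\simeq R^{\tau A}$. It carries $\delta$ to the Frobenius. Thus Theorems \ref{thm:limit} and \ref{thm:layers} also describe the Tate constructions of all the spectra $E^{hK}$ with trivial action. For instance,
$$L_{n-r}E^{hK}\simeq\holim_{A\in\cA_{N,r}}(E^{hK})^{\tau A}.$$

Now let $K$ be trivial, so that $X=E$. By Theorem \ref{thm:etale}, the spectrum $T_{C_p}(E)^{h\F_p^\times}$ is the \'etale $E$-algebra that realizes $Y_{C_p}/\F_p^\times$. The fiber of this scheme over a geometric point of height $m$ is the projective space $\mathbb P^{n-m-1}(\F_p)$. For $m\le n-2$ this set has more than one element, so $\delta\colon E\to T_{C_p}(E)^{h\F_p^\times}$ is not a $K(m)$-equivalence. The last assertion of Corollary \ref{cor:split} therefore holds for all spectra only in the top layer. We do not know whether it extends to lower layers for $X=\ess$.
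\end{ex}

\end{document}
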